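\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\n}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\operatorname{Prob}}

\title[Sharp dimension estimate and rigidity]{Sharp dimension estimate and rigidity for holomorphic functions with polynomial growth on K\"ahler Ricci shrinkers and under nonnegative Ricci curvature}
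\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete K\"ahler manifold of complex dimension $m$ which is a gradient Ricci shrinker or has nonnegative Ricci curvature. We show that for every positive integer $d\le m/C_0$, where $C_0$ is an absolute constant, the holomorphic functions of growth order at most $d$ form a space of dimension at most $\binom{m+d}{d}$, with equality only on flat $\C^m$. No further assumption on curvature or volume growth is made. We also prove a gap theorem: in the same range, a nonflat shrinker has no more such functions than the cylinder $\mathbb{CP}^1\times\C^{m-1}$, up to an error of lower order.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete connected K\"ahler manifold of complex dimension $m$, and let $r$ be the distance to a fixed point. We write $\cO_d(M)$ for the space of holomorphic functions $u$ with $|u|\le C_u(1+r)^d$. A question going back to Yau \cite{Yau} asks whether nonnegative curvature forces the Euclidean bound
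\begin{equation}\label{eqn: Euclidean bound}
\dim\cO_d(M)\le\dim\cO_d(\C^m)=\binom{m+d}{d},\qquad d=1,2,\dots,
\end{equation}
with equality only on $\C^m$. For nonnegative bisectional curvature this was proved by Ni \cite{Ni} under maximal volume growth, and by Chen, Fu, Yin and Zhu \cite{CFYZ} in general. Liu \cite{Liu2016} extended it to nonnegative holomorphic sectional curvature. These proofs bound the vanishing order of a single function by its growth order, and that bound is false under a Ricci curvature assumption alone. When $Ric\ge0$, the case $d=1$ is classical \cite{LT,CCM}. For larger $d$, Liu \cite{Liu2021} obtained a bound of order $d^m$ under maximal volume growth, and Wang \cite{Wang} recently removed the volume assumption. Their constants are not sharp. For harmonic functions, the analogue of (\ref{eqn: Euclidean bound}) has recently been disproved \cite{OAI}.

The same question arises on gradient K\"ahler Ricci shrinkers. These are complete K\"ahler manifolds carrying a real function $f$ such that
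\begin{equation}\label{eqn: soliton}
Ric+\n\n f=\tfrac12 g,
\end{equation}
and they model singularities of the K\"ahler Ricci flow. Munteanu and Wang \cite{MW} proved that $\cO_d(M)$ is finite dimensional on every such shrinker. He and Ou obtained the sharp estimate for $d=1$ in \cite{HO1}. In \cite{HO2}, which is the starting point of this article, they proved $\dim\cO_d(M)\le C(1+d)^{2m+1}$ when the curvature is bounded, with $C$ depending on the geometry.

For shrinkers and for nonnegative Ricci curvature, the works just cited do not give (\ref{eqn: Euclidean bound}) for any $d\ge2$. We prove it in both settings for all degrees up to a fixed fraction of the dimension.

\begin{thm}\label{thm: main}
There is an absolute constant $C_0$ with the following property. Let $M$ be a complete K\"ahler manifold of complex dimension $m$ which is a gradient Ricci shrinker or has nonnegative Ricci curvature. Then for every integer $d$ with $1\le d\le m/C_0$,
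\[
\dim\cO_d(M)\le\binom{m+d}{d}.
\]
Equality holds for one such $d$ if and only if $M$ is holomorphically isometric to $\C^m$.
\end{thm}

In particular, for each fixed degree the question is settled in all but finitely many dimensions. On shrinkers we also determine the asymptotic size of the gap below the Euclidean value.

\begin{thm}\label{thm: gap}
There is an absolute constant $C$ such that, for every nonflat gradient K\"ahler Ricci shrinker of complex dimension $m$ and every integer $d$ with $1\le d\le m/C_0$,
\[
\dim\cO_d(M)\le\Big(1+C\big(\tfrac dm\big)^{3/2}\Big)\binom{m-1+d}{d}.
\]
\end{thm}

Here $\binom{m-1+d}{d}$ is the dimension on the shrinker $\mathbb{CP}^1\times\C^{m-1}$, and the Euclidean dimension is $1+\frac dm$ times this number.

\begin{remark}
We do not prove (\ref{eqn: Euclidean bound}) for $d>m/C_0$. In that range our argument gives it only up to the factor $1+\frac d{m+1}$; see (\ref{eqn: first bound}). The constant $C_0$ is effective, but we have not tried to make it small.
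\end{remark}

\begin{remark}
It matters that $d$ is an integer. For Stenzel's Ricci flat metric \cite{Ste} on the affine quadric in $\C^{m+1}$, the coordinate functions have growth order $\frac m{m-1}$. At this order the quadric has $m+2$ independent functions, while $\C^m$ has $m+1$ if $m\ge3$.
\end{remark}

The proof is carried out on a projective variety determined by $\cO_d(M)$. The curvature assumption enters through a Bochner vanishing theorem for logarithmic tensors on this variety. It implies that the \emph{average} vanishing order of $\cO_d(M)$ at a general point is at most $d$. This step adapts the count of jets by slopes that Lyu and Zhang \cite{LZ} used on Fano manifolds. It is not enough for (\ref{eqn: Euclidean bound}), because on $\C^m$ the average is $\frac m{m+1}d$.

To recover the difference we study the linear system of degree $d$ leading forms at a general point. If its log canonical threshold is large, Demailly's method of producing jets \cite{Dem} shows that all our functions are polynomials of degree at most $d$ in one set of coordinates. If the threshold is small, a probabilistic lemma shows that almost all the leading forms are independent of one distinguished direction. That lemma is in the spirit of Feige's inequality \cite{Fei} and of the Manickam--Mikl\'os--Singhi problem \cite{Pok}. The distinguished directions form a foliation by curves. Depending on its degree, we then either improve the slope inequality or differentiate along the leaves. In both cases we effectively lose one variable.

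Section \ref{section: tensors} contains the analytic estimates. In Section \ref{section: model} we construct the projective model and prove the slope inequality. Section \ref{section: threshold} treats the log canonical threshold. In Section \ref{section: foliation} we study the foliation and prove Theorems \ref{thm: main} and \ref{thm: gap}. The theorems are trivial for compact $M$, so we assume that $M$ is noncompact.

\section{Jets and holomorphic tensors}\label{section: tensors}

\subsection{Leading forms at a general point}\label{subsection: jets}
Let $U$ be a finite dimensional space of holomorphic sections of a line bundle on a connected complex manifold of dimension $n$. Let $U^j_x$ consist of the sections vanishing to order at least $j$ at $x$. After trivializing the line bundle, the Taylor polynomial of degree $j$ defines a map $\gamma_j:U^j_x\to\Sym^jT_x^*$. Denote its image by $G^j_x$. Outside a proper analytic subset the spaces $U^j_x$ form vector bundles, and we call the points of this open set \emph{general}. There we put $r_j=r_j(U)=\dim G^j_x$, so that $\sum r_j=\dim U$.

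If $y\mapsto u_y$ is a local holomorphic section of $U^j$, then its derivative $\pd_vu_y$ in the parameter $y$ lies in $U^{j-1}$, and
\begin{equation}\label{eqn: derivative of leading form}
\gamma_{j-1}(\pd_vu_y)=-\pd_v\gamma_j(u_y).
\end{equation}
On the right we differentiate a polynomial. Thus $\bigoplus G^j_x$ is closed under differentiation.

Choose linear coordinates $x_1,\dots,x_n$ on $T_x$, and order the monomials of each degree lexicographically with $x_n>\dots>x_1$. Let $A_j\subset\mathbb N^n$ be the set of leading exponents of elements of $G^j_x$, and let $A=\bigcup A_j$. Then $\#A_j=r_j$, and $A$ is a \emph{down-set}: if $a\in A$ and $a_i\ge1$, then $a-e_i\in A$. Counting these pairs $(a,i)$ with weight $a_i$ gives
\begin{equation}\label{eqn: shadow}
j\,r_j\le(n+j-1)\,r_{j-1}.
\end{equation}
The numbers $\#\{a\in A_j:a_n=k\}$ depend only on the line $\eta$ spanned by $\pd/\pd x_n$. In particular
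\begin{equation}\label{eqn: rank}
\#\{a\in A_j:a_n\ge1\}=\rk\big(\pd_\eta|_{G^j_x}\big).
\end{equation}

\subsection{Nonnegative Ricci curvature}
By a holomorphic $p$-tensor we mean a holomorphic section of $(T^*M)^{\otimes p}$, possibly with values in a fixed finite dimensional Hermitian space. Such a tensor satisfies the Bochner formula and the Kato inequality
\begin{equation}\label{eqn: Bochner}
\Delta|\tau|^2=2|\n\tau|^2+2\langle Ric(\tau),\tau\rangle,\qquad
\big|\n|\tau|^2\big|^2\le2|\tau|^2|\n\tau|^2,
\end{equation}
where $Ric$ acts as a derivation. In this subsection $Ric\ge0$, so $\log|\tau|$ is subharmonic. The spaces $\cO_d(M)$ are finite dimensional by \cite{CM}. The next two lemmas are modeled on the lemma on the logarithmic derivative and on the associated curves of value distribution theory.

\begin{lem}\label{lem: log derivative}
Let $\tau_1,\dots,\tau_l$ be nonzero holomorphic tensors with polynomial growth, and let $e\ge0$. Suppose a nonzero holomorphic $p$-tensor $\tau$ satisfies
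\[
|\tau|\le C(1+r)^e\Big(\sum_j\frac{|\n\tau_j|}{|\tau_j|}\Big)^p
\]
almost everywhere. Then $\tau$ has polynomial growth, and $p\le e$.
\end{lem}

\begin{proof}
For $R\ge1$ let $B_R=\{r<R\}$, and put
\[
\mu_j(R)=\sup_{B_R}\log|\tau_j|,\qquad \omega(R)=1+\sum_j\big(\mu_j(4R)-\mu_j(R)\big).
\]
The function $\mu_j(4R)-\log|\tau_j|$ is nonnegative and superharmonic on $B_{4R}$. By the weak Harnack inequality \cite{Sal}, there is $s=s(m)\in(0,1]$ such that its $L^s$ average over $B_{2R}$ is at most $C\omega(R)$. Integrating (\ref{eqn: Bochner}) against the square of a cut-off function shows that the $L^2$ average of $R|\n\tau_j|e^{-\mu_j(4R)}$ over $B_{2R}$ is bounded independently of $R$.

On $B_{2R}$, the subharmonic function $w=\log|\tau|-(e-p)\log R$ satisfies
\[
w\le C+p\sum_j\Big(\log^+\big(R|\n\tau_j|e^{-\mu_j(4R)}\big)+\mu_j(4R)-\log|\tau_j|\Big).
\]
The $L^s$ mean value inequality of Li and Schoen \cite{LS}, applied to $w^+$, gives
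\[
\sup_{B_R}\log|\tau|\le(e-p)\log R+C\omega(R).
\]
Since $\mu_j(R)=O(\log R)$, we have $\omega(R)=O(\log R)$, so $\tau$ has polynomial growth. Also $\sum_{i\le k}\omega(4^i)=O(k)$, so $\omega$ is bounded along a sequence tending to infinity. As $\tau\ne0$, this forces $p\le e$.
\end{proof}

\begin{lem}\label{lem: rank}
Let $V\subset\cO_d(M)$ be a subspace containing the constants. Then the transcendence degree of the algebra $\C[V]$ equals the generic rank of the holomorphic map defined by $V$.
\end{lem}

\begin{proof}
We first show that every nonzero subspace $U\subset\cO_e(M)$ satisfies
\begin{equation}\label{eqn: average order on M}
\sum_jj\,r_j(U)\le e\dim U.
\end{equation}
Fix an inner product on $U$. Put $n_j=\sum_{i<j}r_i$ and $p_j=\sum_{i<j}ir_i$. At general points,
\[
W_j=\bigotimes_{i<j}\det\big(\gamma_i:U^i/U^{i+1}\to\Sym^iT^*\big)
\]
is a nonzero $p_j$-tensor with values in $\Lambda^{n_j}U^*$. In local coordinates its components are constant multiples of the minors of the matrix $(\pd^au)$ having $r_i$ rows of order $i$ for each $i<j$. Hence $W_j$ is holomorphic on all of $M$.

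Let $\mathrm{II}_i$ be the second fundamental form of $U^i$ in the trivial bundle $U$. By (\ref{eqn: derivative of leading form}), $\|\gamma_i\|\le C\|\gamma_{i-1}\|\,|\mathrm{II}_i|$. Locally $W_i$ is the product of a tensor and a Pl\"ucker vector of the annihilator of $U^i$, so $|\mathrm{II}_i|\le C|\n W_i|/|W_i|$. Since $\|\gamma_0\|\le C(1+r)^e$, we obtain
\[
|W_{j+1}|\le C(1+r)^{en_{j+1}}\Big(\sum_{i=1}^j\frac{|\n W_i|}{|W_i|}\Big)^{p_{j+1}}.
\]
By induction and Lemma \ref{lem: log derivative}, each $W_j$ has polynomial growth and $p_j\le en_j$. For large $j$ this is (\ref{eqn: average order on M}).

Now let $k$ be the generic rank, and let $U\subset\cO_{ld}(M)$ be spanned by products of $l$ elements of $V$. Near a generic point these functions depend on $k$ coordinates only, so $r_j(U)\le\binom{k+j-1}j$. By (\ref{eqn: average order on M}), the orders $j\le2ld$ account for at least half of $\dim U$. Therefore $\dim U=O(l^k)$, and the transcendence degree is at most $k$. The reverse inequality is clear.
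\end{proof}

\subsection{Gradient K\"ahler Ricci shrinkers}
In this subsection $(M,g,f)$ satisfies (\ref{eqn: soliton}). Let $S$ be the scalar curvature, which is nonnegative \cite{Chen}, and normalize $f$ by $S+|\n f|^2=f$. With $\Delta_f=\Delta-\n_{\n f}$ we have $\Delta_ff=m-f$. By \cite{CZ}, $2\sqrt f-r$ is bounded and the volume growth is polynomial.

Let $\varphi_t$ be the flow of the real holomorphic vector field $2\n f$. We call a tensor \emph{homogeneous of degree} $\lambda$ if $\varphi_t^*\tau=e^{\lambda t}\tau$.

\begin{lem}\label{lem: homogeneous}
The space $\cO_d(M)$ is spanned by homogeneous functions $u$ of degrees $\lambda\in[0,d]$, and these satisfy $\int|\n u|^2e^{-f}<\infty$. The conclusion of Lemma \ref{lem: rank} holds on $M$.
\end{lem}

\begin{proof}
The flow of the Killing field $J\n f$ acts on the finite dimensional space $\cO_d(M)$ \cite{MW}, and it is unitary for $L^2(e^{-f})$. Its eigenfunctions are homogeneous, since they are holomorphic. From $|\n f|^2\le f$ we get $r(\varphi_t(x))\le C_xe^t$ for $t\ge0$, so $\lambda\le d$. A homogeneous function satisfies $\Delta_fu=-\frac\lambda2u$. A cut-off argument gives $\int|\n u|^2e^{-f}=\frac\lambda2\int|u|^2e^{-f}$, and in particular $\lambda\ge0$. This decomposition appears in \cite{HO1}.

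By Sun and Zhang \cite[Theorem 3.1]{SZ}, there is a surjective projective morphism with connected fibers from $M$ onto a normal affine cone, and $J\n f$ has positive weights on the nonconstant homogeneous regular functions of this cone. A homogeneous holomorphic function descends to the cone, and Taylor expansion at the vertex shows that it is regular. So the map defined by $V$ is algebraic, and its generic rank is the transcendence degree of $\C[V]$.
\end{proof}

\begin{lem}\label{lem: shrinker Bochner}
Let $\tau=\sigma/Q$ be a nonzero holomorphic $p$-tensor, homogeneous of degree $\lambda$. Suppose $Q$ is a homogeneous holomorphic function with polynomial growth, and $\sigma$ is a finite sum of tensors $P\,du_1\otimes\dots\otimes du_p$ with $P,u_i$ holomorphic of polynomial growth. Then $\lambda\ge p$. If $\lambda=p$, then $|\tau|$ is constant.
\end{lem}

\begin{proof}
We first check that $\log^+|\tau|\in L^1(e^{-f})$. Lemma \ref{lem: homogeneous} gives this for $\log^+|\sigma|$. For $K>0$, the function $v=\min\{\log^+(1/|Q|),K\}$ is nonincreasing along $\varphi_t$. Let $\chi\ge0$ be a nonincreasing cut-off function. Integrating the divergence of $\chi(f)ve^{-f}\n f$ gives
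\[
0\le\int\chi(f)\,v\,(m-f)\,e^{-f}.
\]
Hence $\int_{f\ge m+1}ve^{-f}\le m\int_{f\le m}ve^{-f}$. The right side is bounded independently of $K$, because $\log|Q|$ is locally integrable. This proves the integrability.

Homogeneity gives $\n_{\n f}|\tau|^2=\lambda|\tau|^2-2\langle(\n\n f)(\tau),\tau\rangle$. Together with (\ref{eqn: soliton}) and (\ref{eqn: Bochner}), this shows that $w=\log|\tau|^2$ satisfies $\Delta_fw\ge p-\lambda$.

Suppose $\lambda\le p$. For each $K\in\mathbb R$, the function $w_K=\max\{w,K\}$ lies in $L^1(e^{-f})$, and $\Delta_fw_K\ge(p-\lambda)1_{\{w>K\}}$ as measures. Take $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The functions $\Delta_f\chi(f/R)$ are uniformly bounded and supported in $\{f\ge R\}$. Integrating against $\chi(f/R)e^{-f}$ and letting $R\to\infty$, we find $\Delta_fw_K=0$. Thus $\lambda=p$, and the strong maximum principle, applied to every $w_K$, shows that $w$ is constant.
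\end{proof}

\section{A slope inequality on a projective model}\label{section: model}

\subsection{The model and its degree function}
From now on $M$ is a gradient K\"ahler Ricci shrinker or has $Ric\ge0$, and $d$ is a positive integer. Let $V\subset\cO_d(M)$ be a subspace containing the constants, and put $N=\dim V$. We call the transcendence degree $n$ of $\C[V]$ the \emph{rank} of $V$. By Lemmas \ref{lem: rank} and \ref{lem: homogeneous}, $n\le m$. We assume $n\ge1$.

Take the closure of $\operatorname{Spec}\C[V]\subset\C^{N-1}$ in $\mathbb{CP}^{N-1}$. Choose a resolution $X$ of it such that the pullback $H$ of the hyperplane at infinity has simple normal crossing support $D$. Then $H$ is big, and $\cO_X(H)$ is generated by its space of sections $V$. We write $\Omega=\Omega^1_X(\log D)$.

\begin{prop}\label{prop: vanishing}
Let $p,q\ge0$ be integers. If $\Omega^{\otimes p}\otimes\cO_X(qH)$ has a nonzero section, then $p\le qd$. If $M$ is a shrinker, $n=m$, and $d(K_X+D)+mH$ has a nonzero section, then $M$ is flat $\C^m$.
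\end{prop}

\begin{proof}
The map $X\setminus D\to\operatorname{Spec}\C[V]$ is proper and birational. So $V$ defines a meromorphic map from $M$ to $X\setminus D$, which has generic rank $n$ and is holomorphic outside a set of codimension two. By Hartogs' theorem, a nonzero section pulls back to a nonzero holomorphic $p$-tensor $\tau$ on $M$.

Near any point of $X$, the bundle $\cO_X(H)$ is generated by an element of $V$, and $\Omega$ has a frame consisting of logarithmic differentials of rational functions. By compactness there are finitely many nonzero $P_j\in\C[V]$ such that, outside a proper analytic subset of $M$,
\begin{equation}\label{eqn: pointwise bound}
|\tau(v_1,\dots,v_p)|\le C\,|V|^q\prod_{i=1}^p\sum_j|d\log P_j(v_i)|.
\end{equation}
Here $|V|$ is the sum of the absolute values of a basis. If $Ric\ge0$, Lemma \ref{lem: log derivative} gives $p\le qd$.

Suppose $M$ is a shrinker. Write $\tau=\sigma/Q$, where $Q\in\C[V]$ and $\sigma$ is a sum of tensors $P\,du_1\otimes\dots\otimes du_p$ with $P,u_i\in\C[V]$. Let $\sigma_*$ and $Q_*$ be their homogeneous components of highest degree, and let $\lambda$ be the degree of $\tau_*=\sigma_*/Q_*$. As $t\to\infty$, we have $e^{-\lambda t}\varphi_t^*\tau\to\tau_*$ locally uniformly away from the zeros of $Q_*$. By the maximum principle the convergence holds everywhere, so $\tau_*$ is holomorphic.

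At a generic point, $\varphi_t^*d\log P_j$ converges and $|V|\circ\varphi_t\le Ce^{dt}$. Thus (\ref{eqn: pointwise bound}) gives $\lambda\le qd$, while Lemma \ref{lem: shrinker Bochner} gives $\lambda\ge p$.

For the last assertion, take $p=md$ and $q=m$. Then $\tau_*$ is a section of $K_M^d$ with constant norm. Hence $Ric=0$ and $\n\n f=\frac12g$, so $M$ is Euclidean.
\end{proof}

\begin{lem}\label{lem: degree}
There is a linear function $\deg$ on $N^1(X)_{\mathbb R}$ which is nonnegative on effective divisors, satisfies $\deg H=d$, and has the property that
\[
\deg\cG\le-p\,\rk\cG
\]
for every $p\ge0$ and every coherent subsheaf $\cG\subset\Omega^{\otimes p}$. In particular $\deg(K_X+D)\le-n$.
\end{lem}

\begin{proof}
Consider the classes $\cL+\frac pdH$, where $\cL$ is a line bundle with a nonzero map to $\Omega^{\otimes p}$. This set is closed under addition. None of its elements is big. This is clear for $p=0$. For $p\ge1$, bigness would make $\cL+(\frac pd-\epsilon)H$ a $\mathbb Q$-effective class for small rational $\epsilon>0$, and a high power would contradict Proposition \ref{prop: vanishing}.

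Since the big cone is open, it is disjoint from the convex cone generated by these classes. Choose a linear function which is positive on the big cone and nonpositive on these classes, and scale it so that $\deg H=d$. For a subsheaf $\cG$ of rank $k$, apply the inequality to $\det\cG\subset\Omega^{\otimes pk}$.
\end{proof}

Thus $\deg$ is a movable class. We will use two facts about slopes with respect to a movable class, proved by Greb, Kebekus and Peternell \cite{GKP}: torsion free sheaves have Harder--Narasimhan filtrations, and reflexive tensor products of semistable sheaves are semistable. Degrees are unchanged by removing a set of codimension two.

\subsection{The average vanishing order}
General points of $X$ will always be taken outside $D$. They form a Zariski open set.

\begin{lem}\label{lem: average order}
Let $\cL$ be a line bundle on $X$ and let $U\subset H^0(X,\cL)$. There are subsheaves $\cG^j\subset\Sym^j\Omega$ with general fibers $G^j_x$ such that $\sum_j\deg\cG^j=-\dim U\cdot\deg\cL$. Consequently
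\[
\sum_jj\,r_j(U)\le\dim U\cdot\deg\cL.
\]
\end{lem}

\begin{proof}
Filter $U\otimes\cO_X$ by the kernels of the maps to the bundles of jets of $\cL$. The $j$-th quotient embeds in $\Sym^j\Omega_X^1\otimes\cL\subset\Sym^j\Omega\otimes\cL$. Let $\cG^j$ be this quotient tensored with $\cL^{-1}$. The identity holds because $U\otimes\cO_X$ has degree zero, and the inequality follows from Lemma \ref{lem: degree}.
\end{proof}

Unless another space is named, $G^j_x$, $r_j$ and $A$ now refer to $V$. We put
\[
\alpha=\frac dn,\qquad N_0=\binom{n+d}d,\qquad h_j=\binom{n+j-1}j,\qquad h'_j=\binom{n+j-2}j.
\]
So $h_j$ and $h'_j$ count the monomials of degree $j$ in $n$ and in $n-1$ variables. For $n\ge2$, direct computation gives
\begin{equation}\label{eqn: binomials}
\begin{gathered}
h_d=\frac{N_0}{1+\alpha}=\sum_{j\le d}h'_j,\qquad h_j-h'_j=h_{j-1}\le\alpha h_j\quad(1\le j\le d),\\
h_{d-1}\ge h'_{d-1}\ge(\alpha-4\alpha^2)N_0,\qquad \sum_{j\le d-2}h_j\le\sum_{j\le d-2}(d-1-j)h_j\le\alpha^2N_0.
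\end{gathered}
\end{equation}
Lemma \ref{lem: average order} says that $\sum(j-d)r_j\le0$. Therefore
\begin{equation}\label{eqn: excess}
\sum_{j>d}r_j\le\sum_{j\le d}(d-j)h_j=\frac d{n+1}N_0\le\alpha N_0.
\end{equation}
This has two consequences:
\begin{gather}
N\le\Big(1+\frac d{n+1}\Big)N_0=\binom{n+1+d}d,\label{eqn: first bound}\\
\sum_{j\le d}(h_j-r_j)\le N_0-N+\alpha N_0\le2\alpha N_0-(N-h_d).\label{eqn: deficit}
\end{gather}

\section{The log canonical threshold of the leading forms}\label{section: threshold}

At a general point $x$, regard $G^d_x$ as a linear system on the projective space of lines in $T_xX$. Let $\ell(x)$ be the log canonical threshold of its base ideal, with $\ell(x)=0$ if $G^d_x=0$. In this section $n\ge2$. We use the standard properties of multiplier ideals from \cite[Chapter 9]{Laz}.

\subsection{Large threshold}

\begin{prop}\label{prop: large threshold}
Suppose $\ell(x)>(n+1)/d$ at some general point $x$. Then $d(K_X+D)+nH$ has a nonzero section. Moreover, there are rational functions $z_1,\dots,z_n$ on $X$, forming local coordinates at $x$, such that every element of $V$ is a polynomial of degree at most $d$ in $z_1,\dots,z_n$. In particular $N\le N_0$.
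\end{prop}

\begin{proof}
Blow up $x$, with exceptional divisor $E$, and denote strict transforms by a tilde.

\textbf{Claim.} Let $s>0$ be rational, let $j\ge0$ be an integer, and let $\Theta,Z$ be effective $\mathbb Q$-divisors with $\Theta\sim_{\mathbb Q}sH+Z$ and $x\notin Z$. Suppose $\operatorname{mult}_x\Theta\ge n+j$ and $(E,\tilde\Theta|_E)$ is klt. Then the sections of $K_X+D+\lfloor sH\rfloor+\lceil Z\rceil$ generate $j$-jets at $x$.

To see this, put $\Lambda=D+\lfloor sH\rfloor+\lceil Z\rceil$. For small rational $\epsilon>0$ the divisor
\[
\Theta'=\Theta+\big(D+\lfloor sH\rfloor-(s+\epsilon)H\big)+\big(\lceil Z\rceil-Z\big)
\]
is effective, and it agrees with $\Theta$ near $x$. Also $\Lambda-\Theta'\sim_{\mathbb Q}\epsilon H$ is nef and big. By the restriction theorem, the multiplier ideal of $\tilde\Theta$ is trivial near $E$. So the multiplier ideal $\mathcal J(\Theta')$ is trivial in a punctured neighborhood of $x$. The multiplicity bound shows that it is contained in $\mathfrak m_x^{j+1}$. Nadel's theorem gives $H^1(X,\cO_X(K_X+\Lambda)\otimes\mathcal J(\Theta'))=0$, and the claim follows.

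Let $\Gamma\sim_{\mathbb Q}H$ be the average of the zero divisors of a large number of general elements of $V^d_x\subset H^0(X,\cO_X(H))$. Then $\operatorname{mult}_x\Gamma=d$, and $(E,c\tilde\Gamma|_E)$ is klt for $c\le(n+1)/d$. Apply the claim with $Z=0$, first to $\frac nd\Gamma$ and then to $\frac{n+1}d\Gamma$. We obtain rational $n$-forms $\sigma_0,\dots,\sigma_n$ with $\sigma_0(x)\ne0$ and
\[
Z_0:=\dv\sigma_0+D+\tfrac ndH\ge0,\qquad \dv\sigma_i+D+\tfrac{n+1}dH\ge0,
\]
such that the functions $z_i=\sigma_i/\sigma_0$ are coordinates centered at $x$. The form $\sigma_0^d$ is the required section.

By Lemma \ref{lem: degree}, $\deg Z_0=\deg(K_X+D)+n\le0$. So every component of $Z_0$ has degree zero. Note also that $\dv z_i+Z_0+\frac1dH\ge0$.

Given $u\in V$, choose a polynomial $P$ of degree at most $d$ such that $u'=u-P(z)$ vanishes to order greater than $d$ at $x$. Suppose $u'\ne0$, and let $k>d$ be its order. The divisor $\Gamma'=\dv u'+H+dZ_0$ is effective. For small rational $\epsilon>0$ put
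\[
c=\frac{n-\epsilon k}d,\qquad \Theta=c\,\Gamma+\epsilon\,\Gamma',\qquad s=c+\epsilon<\frac nd,\qquad Z=\epsilon dZ_0.
\]
Then $\operatorname{mult}_x\Theta=n$, and the claim applies with $j=0$. It produces a nonzero section of $K_X+D+\lfloor sH\rfloor+\lceil Z\rceil$. This divisor has degree at most $-n+sd<0$, which is impossible. Hence $u=P(z)$.
\end{proof}

\subsection{Small threshold}
In the rest of the article, $C$ denotes an absolute constant which may change from line to line. The number $\alpha_0>0$ is a small absolute constant, which we decrease finitely many times.

The following lemma says that a linear function of mean zero on the monomials of degree $d$ can only rarely be positive if it is usually very small.

\begin{lem}\label{lem: urn}
Let $\alpha=d/n\le\alpha_0$, and let $c\in\mathbb R^n$ satisfy $\sum c_i=0$ and $\max c_i=1$. Let $a$ and $a^-$ be uniformly distributed among the elements of $\mathbb N^n$ with coordinate sum $d$ and $d-1$, respectively. If $\Prob(c\cdot a>\alpha)\le3\alpha$, then
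\begin{gather}
\Prob(c\cdot a^-\le\alpha-1)\le C\alpha,\label{eqn: urn 1}\\
\Prob\big(c\cdot a-c_i\le\alpha-1\text{ for every $i$ with }a_i\ge1\big)\le C\alpha^2.\label{eqn: urn 2}
\end{gather}
\end{lem}

\begin{proof}
We realize $a^-$ and $a$ by a P\'olya urn. Draw indices $i_1,i_2,\dots$ so that, after $j$ draws in which $i$ has appeared $k$ times, the next draw is $i$ with probability $(1+k)/(n+j)$. The draws are exchangeable, and the vector of counts after $j$ draws is uniformly distributed. Two different draws equal $(i,i')$ with probability $(1+\delta_{ii'})/(n(n+1))$. Hence, for any $w\in\mathbb R^n$,
\begin{equation}\label{eqn: variance}
\E\,w\cdot a=\alpha\sum w_i,\qquad \operatorname{Var}(w\cdot a)\le2\alpha|w|_2^2.
\end{equation}
Put $\xi_j=c_{i_j}$, $Y_j=\xi_1+\dots+\xi_j$, $Y=Y_d=c\cdot a$ and $T=4\E|Y|>0$. Given the first $d-1$ draws, the mean of $\xi_d$ is $Y_{d-1}/(n+d-1)$. In particular $\E|Y_{d-1}|\le T/4$. We will show that $T\le C\alpha$.

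Let $\phi(y)=\max\{-1,\min\{1,y/T\}\}$. Then $\E\,\xi_d\phi(Y_{d-1})\ge0$, so by exchangeability
\[
\frac T4\ge\E\,Y\phi(Y)=d\,\E\,\xi_d\phi(Y)\ge d\,\E\,\xi_d\big(\phi(Y_{d-1}+\xi_d)-\phi(Y_{d-1})\big).
\]
The last integrand is nonnegative. On the event $|Y_{d-1}|\le T/2$, which has probability at least $\frac12$, it is at least $\frac12\min\{\xi_d^2/T,|\xi_d|\}$. Every index has conditional probability at least $1/(2n)$. Therefore
\[
\alpha\sum_i\min\{c_i^2/T,|c_i|\}\le2T.
\]
Write $c=c^0+c^+-c^-$, where $c^0$ contains the entries with $|c_i|\le T$, and $c^\pm\ge0$ contain the positive and negative parts of the others. Then $\alpha|c^0|_2^2\le2T^2$ and $\alpha(|c^+|_1+|c^-|_1)\le2T$. With $Y'=c^0\cdot a-\E\,c^0\cdot a$, we get from (\ref{eqn: variance})
\begin{equation}\label{eqn: decomposition}
\E\,Y'^2\le4T^2,\qquad Y'-c^-\cdot a-2T\le Y\le Y'+c^+\cdot a+2T.
\end{equation}
Since $c^+_i\le1$, we also have $\E(c^+\cdot a)^2\le4T+4T^2$. Thus $\E(Y^+)^2\le36(T+T^2)$, while $\E\,Y^+=T/8$. If $T\ge16\alpha$, then $\E\,Y1_{\{Y>\alpha\}}\ge T/16$, and the Cauchy--Schwarz inequality gives
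\[
3\alpha\ge\Prob(Y>\alpha)\ge\frac{T}{C(1+T)}.
\]
For small $\alpha_0$ we conclude that $T\le C\alpha$ in every case. Now (\ref{eqn: urn 1}) follows from $\E|Y_{d-1}|\le T/4$ and Markov's inequality.

For (\ref{eqn: urn 2}), we may discard the event $|Y'|>\frac14$, which has probability at most $64T^2$. Put $\zeta_j=c^-_{i_j}$, and choose $j_0\le d$ with $\xi_{j_0}$ smallest. On the event in (\ref{eqn: urn 2}) we have $Y-\xi_{j_0}\le\alpha-1<0$. This forces $\xi_{j_0}\le0$, so $-\xi_{j_0}\ge\max\zeta_j$. By (\ref{eqn: decomposition}),
\[
\sum_j\zeta_j-\max_j\zeta_j\ge1-\alpha-\tfrac14-2T\ge\tfrac12.
\]
It follows that $\sum_{j\ne j'}\zeta_j\zeta_{j'}\ge\frac14$. The expectation of this sum is at most $2\alpha^2|c^-|_1^2\le8T^2$, and Markov's inequality finishes the proof.
\end{proof}

\begin{prop}\label{prop: small threshold}
There is an absolute constant $C_1$ with the following property. Suppose $\alpha\le\alpha_0$, $N\ge h_d$, and $\ell(x)\le(n+1)/d$ at a general point $x$. Then there is a line $\eta\subset T_xX$ such that
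\begin{equation}\label{eqn: thin}
\rk\big(\pd_\eta|_{G^j_x}\big)\le C_1\alpha^2N_0\qquad\text{for }j=d,\ d+1.
\end{equation}
\end{prop}

\begin{proof}
By (\ref{eqn: deficit}), the set $A_d$ omits at most $2\alpha N_0\le3\alpha h_d$ of the exponents of degree $d$. In particular $G^d_x\ne0$. Let $\eta$ be a point of the projective space at which the base ideal has threshold at most $(n+1)/d$. Choose coordinates in which $\eta$ is the $x_n$-axis, and define $A$ as in Section \ref{subsection: jets}.

In the chart $x_n=1$, the leading monomial of a form of degree $d$ is its term of lowest weight, for suitable positive integer weights on $x_1,\dots,x_{n-1}$. Rescaling with these weights specializes the base ideal to the monomial ideal with exponents $(a_1,\dots,a_{n-1})$, $a\in A_d$. By semicontinuity \cite{DK}, this ideal also has threshold at most $(n+1)/d$ at the origin.

Howald's theorem \cite{How} now says that $\frac d{n+1}(1,\dots,1)$ is not in the interior of its Newton polyhedron. So there is $\nu\in\mathbb R^n_{\ge0}$ with $\nu_n=0$ and $\sum\nu_i=n$, such that $\nu\cdot a\ge nd/(n+1)$ for all $a\in A_d$. The vector $c_i=1-\nu_i$ satisfies $\sum c_i=0$, $\max c_i=c_n=1$, and
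\[
c\cdot a\le\frac d{n+1}\le\alpha\qquad\text{for all }a\in A_d.
\]
Hence Lemma \ref{lem: urn} applies.

If $a^-+e_n\in A_d$, then $c\cdot a^-\le\alpha-1$. By (\ref{eqn: urn 1}) there are at most $C\alpha h_{d-1}$ such elements. If $a+e_n\in A_{d+1}$, then $a-e_i+e_n\in A_d$ for every $i$ with $a_i\ge1$, because $A$ is a down-set. So $c\cdot a-c_i\le\alpha-1$ for all these $i$. By (\ref{eqn: urn 2}) there are at most $C\alpha^2h_d$ such elements. We conclude by (\ref{eqn: rank}) and (\ref{eqn: binomials}).
\end{proof}

\begin{cor}\label{cor: almost sharp}
Let $k$ be an integer with $d/k\le\alpha_0$. Any subspace of $\cO_d(M)$ which contains the constants and has rank at most $k$ has dimension at most
\[
\Big(1+C\frac{d^2}{k^2}\Big)\binom{k+d}d.
\]
\end{cor}

\begin{proof}
Call the subspace $V$. If its rank $n$ is less than $k$, use (\ref{eqn: first bound}). Let $n=k$, and fix a general point $x$. By Proposition \ref{prop: large threshold} we may assume $\ell(x)\le(n+1)/d$, and we may assume $N\ge h_d$. By Proposition \ref{prop: small threshold}, $A_d$ omits all but $C_1\alpha^2N_0$ of the $h_{d-1}$ exponents with $a_n\ge1$. Together with (\ref{eqn: excess}) and (\ref{eqn: binomials}), this gives
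\[
N\le N_0-h_{d-1}+C_1\alpha^2N_0+\alpha N_0\le(1+C\alpha^2)N_0.\qedhere
\]
\end{proof}

\section{The distinguished foliation}\label{section: foliation}

\subsection{Losing one variable}

\begin{prop}\label{prop: foliation}
Suppose $\alpha\le\alpha_0/2$, and $\ell(x)\le(n+1)/d$ at every general point. Then
\[
N\le h_d+C\alpha^{3/2}N_0.
\]
\end{prop}

\begin{proof}
We may assume $N\ge h_d$.

\emph{Step 1: the line field.} Suppose that at some general point two different lines $\eta,\eta'$ satisfy (\ref{eqn: thin}) for $j=d$. The forms in $G^d_x$ annihilated by $\pd_\eta$ and $\pd_{\eta'}$ depend on $n-2$ variables, so
\[
h_d-r_d\ge h_{d-1}+h'_{d-1}-2C_1\alpha^2N_0\ge(2\alpha-C\alpha^2)N_0.
\]
Then (\ref{eqn: deficit}) gives $N\le h_d+C\alpha^2N_0$, and we are done.

We may therefore assume that at each general point exactly one line satisfies (\ref{eqn: thin}) for $j=d$. It is the line given by Proposition \ref{prop: small threshold}, so it satisfies (\ref{eqn: thin}) for $j=d+1$ as well. The rank condition is Zariski closed, so these lines form a rational line field $\eta$. Let $\cN\subset\Omega$ be the saturated subsheaf of rank $n-1$ annihilating $\eta$, and put
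\[
\cQ=(\Omega/\cN)^{**},\qquad \theta=-\deg\cQ.
\]
Fix a sufficiently general point $x$, and take coordinates on $T_xX$ in which $\eta$ is the $x_n$-axis.

\emph{Step 2: the case $\theta\le\sqrt\alpha$.} Outside a set of codimension two, $\Sym^j\Omega$ is filtered by the degree in $x_n$, with quotients $\Sym^{j-k}\cN\otimes\cQ^k$. The induced quotient $\cG^{j,k}$ of $\cG^j$ has rank $r_{j,k}=\#\{a\in A_j:a_n=k\}$. By Lemma \ref{lem: degree},
\begin{equation}\label{eqn: graded degree}
\deg\cG^{j,k}\le-r_{j,k}\big(j-(1-\theta)k\big).
\end{equation}

We improve this for $\cG^{d,0}\subset\Sym^d\cN$, whose corank we denote by $\kappa=h'_d-r_{d,0}$. Let $-s_1,\dots,-s_{n-1}$ be the Harder--Narasimhan slopes of $\cN$, listed with multiplicity. Lemma \ref{lem: degree} gives $s_i\ge1$ and $\deg\cN\le-n+\theta$. Hence
\[
\sum_i(s_i-1)\ge1-\theta.
\]
The Harder--Narasimhan filtration induces a filtration of $\Sym^d\cN$, whose quotients are tensor products of symmetric powers of semistable sheaves. These quotients are semistable by \cite{GKP}. Choose a basis of the generic fiber of $\cN$ and a monomial order compatible with this filtration, and let $B\subset\mathbb N^{n-1}$ be the set of leading exponents of $\cG^{d,0}$. Intersecting $\cG^{d,0}$ with the filtration, we obtain $\deg\cG^{d,0}\le-\sum_{b\in B}s\cdot b$. The set $B$ omits only $\kappa$ exponents of degree $d$. So for each $i$, at least $h'_{d-1}-\kappa$ of its elements have $b_i\ge1$. It follows that
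\begin{equation}\label{eqn: improved degree}
\deg\cG^{d,0}\le-d\,r_{d,0}-(1-\theta)(h'_{d-1}-\kappa).
\end{equation}

By Lemma \ref{lem: average order}, the degrees of all the $\cG^{j,k}$ add up to $-dN$. Writing $|a|=\sum a_i$, we get from (\ref{eqn: graded degree}) and (\ref{eqn: improved degree})
\[
\sum_{a\in A}\big(|a|-d-(1-\theta)a_n\big)\le-(1-\theta)(h'_{d-1}-\kappa).
\]
Put $\beta=1-\sqrt\alpha\le1-\theta$. A convex combination of the last inequality with $\sum_A(|a|-d)\le0$ gives
\begin{equation}\label{eqn: weighted}
\sum_{a\in A}\big(|a|-d-\beta a_n\big)\le-\beta(h'_{d-1}-\kappa).
\end{equation}

We now bound the left side from below. Let $A'=\{a\in A:a_n=0,\ |a|\le d\}$, so that $\#A'\le h_d-\kappa$. The terms with $a\in A'$ add up to at least $-\alpha N_0$. Every other term with $a_n=0$ is at least $1$.

The remaining elements have the form $a=(a',k)$ with $k\ge1$. If $|a'|=d-i$, the corresponding term equals $k\sqrt\alpha-i$, which is at least $1$ when $i<0$. For fixed $a'$ with $i\ge0$, these terms fall short of $1$ by a total of at most
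\[
\sum_{k\ge1}\big(i+1-k\sqrt\alpha\big)^+\le\frac{(i+1)^2}{\sqrt\alpha}.
\]
Such an $a'$ occurs only if $(a',1)\in A$. By (\ref{eqn: thin}), there are at most $C_1\alpha^2N_0$ of them for each of $i=0$ and $i=1$. For $i\ge2$ there are at most $h_{d-i}\le\alpha^iN_0$. So the total shortfall is at most $C\alpha^{3/2}N_0$, and (\ref{eqn: weighted}) yields
\[
N-\#A'\le\alpha N_0+C\alpha^{3/2}N_0-\beta(h'_{d-1}-\kappa).
\]
Since $\#A'\le h_d-\kappa$ and $\beta h'_{d-1}\ge(\alpha-C\alpha^{3/2})N_0$, the proposition follows in this case.

\emph{Step 3: the case $\theta>\sqrt\alpha$.} For $u\in V$, the differential $du$ is a section of $\Omega\otimes\cO_X(H)$. Projecting it to $\cQ$ defines a linear map
\[
V\longrightarrow H^0\big(X,\cQ\otimes\cO_X(H)\big).
\]
Let $V_0$ be its kernel, $V'$ its image, and $N'=\dim V'$. Near $x$, choose coordinates $(y,t)$ in which $\eta$ is spanned by $\pd_t$. Then the map is $u\mapsto\pd_tu$. The space $V_0$ contains the constants and has rank at most $n-1$. By Corollary \ref{cor: almost sharp},
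\begin{equation}\label{eqn: kernel}
\dim V_0\le(1+C\alpha^2)h_d.
\end{equation}
It remains to show that $N'\le C\alpha^{3/2}N_0$.

The line bundle $\cQ\otimes\cO_X(H)$ has degree $d-\theta$. Put $\rho=\sum_{j<d}r_j(V')$. Lemma \ref{lem: average order} and (\ref{eqn: binomials}) give
\begin{equation}\label{eqn: derivative}
\theta N'\le\sum_{j<d}(d-j)\,r_j(V')\le\rho+\alpha^2N_0.
\end{equation}
The number $\rho$ is the rank of the map sending $u\in V$ to the $(d-1)$-jet of $\pd_tu$ at $x$. Its kernel contains $V_0$. It also contains every $u\in V^d_x$ with $\pd_\eta\gamma_d(u)=0$. By (\ref{eqn: thin}) and (\ref{eqn: binomials}),
\begin{align*}
\rho&\le\dim\big(V/(V_0+V^d_x)\big)+C_1\alpha^2N_0\\
&\le\sum_{j<d}\big(h'_j-r_j(V_0)\big)+C\alpha^2N_0.
\end{align*}
The leading forms of $V_0$ involve only $n-1$ variables. So by (\ref{eqn: shadow}), the ratio $r_j(V_0)/h'_j$ is at most $1$ and is nonincreasing in $j$. Since $\sum_{j<d}h'_j=\frac d{n-1}h'_d$, the last sum is at most $2\alpha\big(h'_d-r_d(V_0)\big)$.

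The estimate (\ref{eqn: excess}) applies equally to $V_0\subset H^0(X,\cO_X(H))$. Using $\dim V_0=N-N'\ge h_d-N'$, we find
\[
h'_d-r_d(V_0)\le h_d-\dim V_0+\alpha N_0\le N'+\alpha N_0.
\]
Thus $\rho\le2\alpha N'+C\alpha^2N_0$. Substituting in (\ref{eqn: derivative}) gives $(\sqrt\alpha-2\alpha)N'\le C\alpha^2N_0$, so $N'\le C\alpha^{3/2}N_0$. Together with (\ref{eqn: kernel}), this finishes the proof.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: gap}]
Take $V=\cO_d(M)$, and assume $d/m\le\alpha_0/2$. We claim that at least one of the following holds.
\begin{enumerate}
\item $\dim V\le\big(1+C(d/m)^{3/2}\big)\binom{m-1+d}d$.
\item $V$ has rank $m$, and the conclusions of Proposition \ref{prop: large threshold} hold.
\end{enumerate}
If the rank is less than $m$, then (1) follows from Corollary \ref{cor: almost sharp} with $k=m-1$. If the rank is $m$ and $\ell(x)>(m+1)/d$ at some general point, then (2) holds. In the remaining case, Proposition \ref{prop: foliation} gives (1).

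Choose $C_0\ge2/\alpha_0$ so large that $C(d/m)^{3/2}<d/m$ whenever $d\le m/C_0$. Then in case (1) we have $\dim V<\binom{m+d}d$. In case (2) we have $\dim V\le\binom{m+d}d$. This proves the inequality in Theorem \ref{thm: main}, and shows that equality can occur only in case (2).

Suppose $M$ is a shrinker and (2) holds. Then $d(K_X+D)+mH$ has a nonzero section, so $M$ is flat $\C^m$ by Proposition \ref{prop: vanishing}. This proves Theorem \ref{thm: gap}, and the rigidity statement for shrinkers.

Finally, suppose $Ric\ge0$ and $\dim V=\binom{m+d}d$. Then $V$ consists of all polynomials of degree at most $d$ in $z_1,\dots,z_m$. Each $z_i$ is a meromorphic function on $M$ with $z_i^d\in\cO_d(M)$, so it is holomorphic with at most linear growth. The constant $1$ and the real and imaginary parts of the $z_i$ are $2m+1$ linearly independent harmonic functions of at most linear growth. By the theorem of Cheeger, Colding and Minicozzi \cite{CCM}, $M$ is isometric to $\mathbb R^{2m}$. Its complex structure is parallel, so $M$ is holomorphically isometric to $\C^m$. Conversely, equality holds on $\C^m$.
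\end{proof}

\end{document}
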